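\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\lcp}{\mathit{lcp}}
\newcommand{\occ}{\mathit{occ}}
\newcommand{\dslcp}{\mathit{DS}_{\!\mathit{lcp}}}
\newcommand{\Search}{\mathit{Search}}
\newcommand{\GGG}{\mathscr{G}}
\newcommand{\HHH}{\mathscr{H}}

\begin{document}

\title{Indexing a Fully Dynamic Text in Near-Logarithmic Time per Edit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We give a linear-space index for a text of length at most $n$ that
  may be edited anywhere, by inserting a symbol, deleting a symbol, or
  moving a substring of any length. An edit takes
  $O(\log n\,(\log\log n)^4)$ worst-case time, and the $\occ$
  occurrences of a pattern of length $m$ are reported in $O(m+\occ)$
  worst-case time. The best previous update time was $O(\log^2 n)$,
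  with high probability. The new bound is optimal up to a power of
  $\log\log n$. The index is deterministic for constant alphabets. For
  larger alphabets its only randomized part is one hash table.

  Like its predecessors, the index samples the text at $O(\log n)$
  scales, but it avoids paying logarithmic time at each of them. The
  substrings of one scale are kept sorted by means of the order already
  known at the scale below. The range searching structures become
  shallower as the scale grows, so that their update costs form a
  harmonic series.
\end{abstract}

\section{Introduction}
\label{sec:intro}

An index for a text $T$ finds the occurrences of a pattern without
scanning $T$. When $T$ is fixed, a suffix tree reports the $\occ$
occurrences of a pattern of length $m$ in $O(m+\occ)$ time. When $T$
changes, the basic question is how much work per change is needed to
preserve this query time.

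Much is known if $T$ changes only at one end. Amir, Franceschini,
Grossi, Kopelowitz, Lewenstein and Lewenstein~\cite{AFGKLL} maintain a
suffix tree in $O(\log n)$ worst-case time per symbol, as an application
of a general method for placing long keys in comparison-driven data
structures. Faster constructions appear in~\cite{BI,Kop}. Kucherov and
Nekrich obtained indexes with constant time per symbol, first for
constant alphabets~\cite{KN17} and recently, with high probability, for
integer alphabets~\cite{KN26}.

These results concern a special case of \emph{dynamic indexing}, where
the text can be edited at any place. Gu, Farach and Beigel~\cite{GFB}
support fast edits, but their query time grows with the number of edits
made. Ferragina and Grossi~\cite{FG} have optimal queries and
$O(\sqrt n)$ update time. Sahinalp and Vishkin~\cite{SV} reduced the
update time to $O(\log^3 n)$. Alstrup, Brodal and Rauhe~\cite{ABR}
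reached $O(\log^2 n\log\log n\log^* n)$, with an additive
$O(\log n\log\log n)$ in the query time. The best bound we know of is
due to Gawrychowski, Karczmarz, Kociumaka, {\L}\c{a}cki and
Sankowski~\cite{GKKLS}: $O(\log^2 n)$ time per update with high
probability, and $O(m+\occ)$ per query. Later work provides compressed
space~\cite{NIIBT,NT} or access to the suffix array~\cite{KK22}, at a
higher cost per edit.

The term $\log^2 n$ has a simple source. An edit changes the
representation of the text at $\Theta(\log n)$ scales. At each scale a
few long strings must be inserted into sorted lists, and a few points
into a range searching structure. Each of these insertions costs
logarithmic time.

In this paper we reduce both costs. We consider the following
operations, where places in the text are given by their indices.
\begin{itemize}
\item \textit{Insert} and \textit{Delete} add or remove one symbol.
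\item \textit{Move} cuts out a substring and pastes it elsewhere.
\item \textit{Find}$(P)$ reports all the occurrences of $P$.
\end{itemize}
Splitting and concatenating the strings of a collection reduce to $O(1)$
such edits, if the strings are stored in one text with separators. The
model is the word RAM with words of $\Theta(\log n)$ bits, where $n$ is
a bound on the text length that is fixed in advance. The index of the
empty text is set up once, in $O(n(\log\log n)^2)$ time. An occurrence
is reported as a pointer to a symbol of the text together with an
offset, and can be converted to an index in $O(\log n)$
time.\footnote{Some convention of this kind is necessary. Over a large
  alphabet, returning the index of a symbol that occurs once is the list
  indexing problem, which needs $\Omega(\log n/\log\log n)$ query time
  if updates take polylogarithmic time~\cite{FS}.}

\begin{theorem}
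  \label{the:main}
  A text of length at most $n$ over an integer alphabet of size
  $n^{O(1)}$ can be maintained in $O(n)$ words so that, in the worst
  case,
  \begin{itemize}
  \item Insert, Delete and Move take $O(\log n\,(\log\log n)^4)$ time;
  \item Find takes $O(m+\occ)$ time.
  \end{itemize}
  For a constant alphabet the data structure is deterministic. For
  larger alphabets the answers are always correct and the update bound
  holds with high probability. Alternatively, the structure is
  deterministic for these alphabets too, with an additive
  $O(\log n\,(\log\log n)^4)$ in the time for Find.
\end{theorem}

A simple reduction (Theorem~\ref{the:lower}) shows that every index with
this query time needs $\Omega(\log n/\log\log n)$ time per edit. The
complexity of dynamic indexing is therefore determined up to a power of
$\log\log n$. We do not close this remaining gap.

The index selects, at each scale, a set of positions called
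\emph{anchors}, and keeps them sorted by the text to their left and to
their right. Three ideas give the speed-up.
\begin{enumerate}
\item The string next to an anchor is described by two strings of the
  previous scale and one integer. It can then be put in its sorted place
  by $O(1)$ predecessor searches, with no binary search. For this to
  work on periodic text, the first anchor after a long periodic stretch
  must not depend on what follows the stretch. We construct anchors with
  this property.
\item A scale is only queried by patterns of comparable length, and a
  long pattern can pay for a slow range query. The fan-out of the range
  structure can thus grow geometrically with the scale. The heights of
  all these structures add up to $O(\log n\log\log n)$.
\item A pattern too short to pay for any range query has nearly
  logarithmic length. For such patterns we can afford to index every
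  position.
\end{enumerate}

Several ingredients come from earlier work. Locally consistent parsing
is due to~\cite{MSU,SV}, and it is combined with range searching
in~\cite{ABR,GKKLS}. Our anchors are a variant of the partitioning sets
of~\cite{BGP} and the synchronizing sets of~\cite{KK19,KK22}. Ordering
strings by pairs of shorter strings goes back to~\cite{KMR}, and
ordering periodic strings by the place and direction of the first break
is used in~\cite{KK19}. Predecessor search in a list is used to insert
suffixes in~\cite{BI,Kop,KN17}, and~\cite{KN17} separates patterns by
length and groups symbols into blocks. From~\cite{AFGKLL} we take the
$\dslcp$~list and the comparison of strings on the fly.

Section~\ref{sec:technique} presents the technique for sorted strings
and states what we need from range searching. Section~\ref{sec:anchors}
defines the anchors, and Section~\ref{sec:index} shows how to maintain
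them. Sections~\ref{sec:long} and~\ref{sec:short} treat long and short
patterns. The range structure is implemented in Section~\ref{sec:range},
and the lower bound is in Section~\ref{sec:lower}.

\section{The General Technique for Sorted Strings}
\label{sec:technique}

We assume that $n$ exceeds a suitable constant, and set
\[
  \lambda=\lceil\log\log n\rceil^2,\qquad L=\lambda\lceil\log n\rceil .
\]
The update time we aim for is $O(\lambda^2\log n)$. Symbols are integers
of $\omega=O(\log n)$ bits. We write $\lcp(x,y)$ for the length \emph{in
  bits} of the longest common prefix of $x$ and $y$. To \emph{compare}
two strings is to find their $\lcp$ and their lexicographic order.

We use three known data structures. Each is deterministic, takes linear
space, and has the following worst-case bounds on $O(n)$ elements.
\begin{itemize}
\item A list supports insertion next to a given element, deletion, and
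  testing which of two elements comes first, in $O(1)$ time~\cite{DS}.
  For a sorted list of strings, the $\dslcp$~list
  \cite[Theorem~1]{AFGKLL} also returns the $\lcp$ of any two elements
  in $O(1)$ time. Its updates take $O(1)$ time, provided that an
  inserted string comes with its $\lcp$ values with its two neighbors.
\item In a \emph{colored list} every element has an integer color, and
  the number of colors is not restricted. Insertion next to a given
  element, deletion, and finding the nearest element of a given color
  before or after a given element take $O(\lambda)$ time~\cite{Mor}.
\item A set of $O(\log n)$-bit integers supports insertion, deletion,
  predecessor and successor in $O(\lambda)$ time~\cite{AT}.
\end{itemize}

\subsection{Lexicons}

A \emph{lexicon} is a collection of \emph{items}, each standing for a
string of one common length $\ell$. The strings are not stored. The
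distinct strings, called \emph{entries}, are kept in a $\dslcp$~list.
Each entry has a doubly linked list of its items, and each item points
to its entry. Any two items can thus be compared in $O(1)$ time. An
entry is deleted together with its last item.

When $\ell$ is small we can maintain a lexicon \emph{directly}: we keep
a balanced tree on the entries and insert an item in $O(\ell\log n)$
time by reading strings. For large $\ell$ we use triples $(F,\kappa,S)$,
where $\kappa$ is an $O(\log n)$-bit integer and $F$ and $S$ are entries
of two other lexicons, which may coincide. Triples are ordered
lexicographically. An assignment of triples to the items is a
\emph{description} if, for all items $x$ and $y$,
\begin{enumerate}
\item if the triple of $x$ is at most that of $y$, then the string of
  $x$ is at most that of $y$;
\item the $\lcp$ of the two strings can be computed in $O(1)$ time from
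  the triples and $O(1)$ further words supplied with them.
\end{enumerate}

\begin{lemma}
  \label{lem:lexicon}
  A multiset of triples can be kept in linear space so that insertion,
  deletion, and finding the predecessor or successor of any triple take
  $O(\lambda)$ time, as long as no entry used by a stored triple is
  deleted. Consequently, in a lexicon with a description, an item with a
  given triple can be inserted or deleted in $O(\lambda)$ time.
\end{lemma}

\begin{proof}
  With each lexicon we keep a colored list that has one separator per
  entry, in sorted order. To put a \emph{token} on an entry is to insert
  a colored element after its separator. Every entry $F$ in use as a
  first component gets a token of a reserved color, and an integer
  search structure on the values $\kappa$ used with it. Every pair
  $(F,\kappa)$ in use gets its own color from a pool of free colors. The
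  triple $(F,\kappa,S)$ is a token of that color on $S$.

  The predecessor of $(F,\kappa,S)$ is the last token of color
  $(F,\kappa)$ on an entry up to $S$. If there is none, it is the last
  token of color $(F,\kappa')$ for the largest $\kappa'<\kappa$ used
  with $F$. If there is no such $\kappa'$, we go to the previous first
  component in use, take its largest integer, and take the last token of
  that color. Successors are symmetric. A search or an update makes
  $O(1)$ calls to the structures listed above.

  To insert an item $x$, find the items $x^-$ and $x^+$ whose triples
  precede and succeed its own, and compare $x$ with both. If its string
  equals one of theirs, $x$ joins that entry. Otherwise the entries of
  $x^-$ and $x^+$ are adjacent by property~1, and we know the two $\lcp$
  values needed to create an entry between them.
\end{proof}

\subsection{Searching in lexicons}
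\label{sub:fly}

Let $Z$ be an explicit string with $|Z|\le\ell$. To \emph{test} an item
is to decide whether its string starts with $Z$, and if not, on which
side of $Z$ it lies. We do so on the fly, as in
\cite[Lemma~1]{AFGKLL}. We remember the tested item $z$ that has the
longest match with $Z$, say of $\mu$ symbols. If the next item $y$
shares fewer than $\mu$ symbols with $z$, then $y$ lies on the same side
of $Z$ as of $z$. Otherwise we scan $y$ from offset $\mu$, and $y$
replaces $z$. Hence $t$ tests take $O(t+|Z|)$ time, plus at most one
jump into the string of an item per test.

We shall search in two lexicons at once, using the following theorem. It
is proved in Section~\ref{sec:range}.

\begin{theorem}
  \label{the:range}
  Consider at most $N$ points, each of which appears in two lists $X$
  and $Y$. Let $B\ge2$ be an integer, let $h=\lceil\log_B 3N\rceil$, and
  assume $Nh=O(n)$. The following operations can be supported
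  deterministically, with worst-case bounds, in $O(Nh)$ space.
  \begin{itemize}
  \item Insert a point at given places in $X$ and $Y$, or delete a
    point, in $O(h\lambda)$ time.
  \item Report the $t$ points that lie in an interval of $X$ and in an
    interval of $Y$. Each interval is specified by a test that tells
    whether a point is before, in, or after it. This takes $O(Bh)$ tests
    and $O(Bh\lambda+t)$ further time.
  \end{itemize}
\end{theorem}

\section{Anchors}
\label{sec:anchors}

Extend $T$ infinitely in both directions with a symbol \$ that occurs in
no text or pattern. \emph{Position} $i$ is the boundary between $T[i-1]$
and $T[i]$, and $T[i,j)$ is the fragment between positions $i$ and $j$.
We use two consequences of the theorem of Fine and Wilf~\cite{FW}.
\begin{itemize}
\item[(P1)] If a string with shortest period $p$ has a substring of
  length at least $p+q$ with period $q$, then $p$ divides $q$.
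\item[(P2)] If two fragments have periods at most $\tau$ and overlap in
  at least $2\tau$ symbols, then they and their union have the same
  shortest period.
\end{itemize}

An integer $\gamma=O(\log^* n)$ is fixed below. Let $c=3\gamma+8$,
$\tau_0=2$ and $\tau_k=\lfloor3\tau_{k-1}/2\rfloor$, so that
$4/3\le\tau_k/\tau_{k-1}\le3/2$. Put
\[
  \rho_k=c\tau_k,\qquad r_k=\rho_k+\gamma\tau_k\le2\rho_k,\qquad
  \ell_k=20\rho_k .
\]
The choice of $c$ gives
\begin{equation}
  \label{eq:slack}
  r_{k-1}+2\tau_k\le\tfrac34(4\gamma+8)\tau_k+2\tau_k=\rho_k .
\end{equation}
The \emph{levels} are $k=0,\dots,K$, where $K=O(\log n)$ is the least
integer with $\ell_K\ge n$. The \emph{right $k$-context} of a position
$i$ is $T[i,i+\ell_k)$. Its \emph{left $k$-context} is the reverse of
$T[i-\ell_k,i)$.

\subsection{Selecting the anchors}

Every position is a $0$-anchor. For $k\ge1$, the \emph{window} of $i$ at
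level $k$ is $T[i-\rho_k,i+\rho_k)$, and $i$ is \emph{$k$-periodic} if
its window has a period at most $\tau_k$. The \emph{candidates} of level
$k$ are the $(k-1)$-anchors that are not $k$-periodic. There are
finitely many, since all lie within distance $\rho_1$ of the text
proper. A \emph{chain} is a maximal sequence $i_0<\dots<i_t$ of
consecutive candidates with $i_{j+1}-i_j\le\tau_k$ for all $j$.

Neighbors in a chain have different windows, as otherwise their distance
would be a period of those windows. Write each window as a bit string,
with its right half first and its reversed left half second. For $j<t$,
label $i_j$ with the first bit index at which the windows of $i_j$ and
$i_{j+1}$ differ, together with the bit of the window of $i_j$ at that
index. Neighbors get different labels, of $O(\log n)$ bits.
Deterministic coin tossing~\cite{CV} reduces them to $O(1)$ possible
labels, still different for neighbors. It takes a fixed number
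$O(\log^* n)$ of rounds, in each of which a label is recomputed from the
adjacent ones.

Now select $i_0$ and $i_t$. Then, for each possible label in turn,
select the candidates with that label that have no selected neighbor.
The selected candidates are the \emph{$k$-anchors}. If $t\ge2$,
consecutive selected candidates are two or three steps apart in the
chain. We fix $\gamma$ so that the decision for a candidate depends only
on which positions within distance $\gamma\tau_k$ are candidates, and on
their windows.

A \emph{$k$-gap} is a maximal fragment, possibly infinite, with no
$k$-anchor strictly inside it.

\begin{lemma}
  \label{lem:anchors}
  The following hold for every $k$.
  \begin{enumerate}
  \item[(a)] Whether $i$ is a $k$-anchor depends only on the string
    $T[i-r_k,i+r_k)$.
  \item[(b)] Any three $k$-anchors span a distance of at least $\tau_k$.
  \item[(c)] A $k$-gap longer than $3\tau_k$ has a period at most
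    $\tau_k$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The claims are clear for $k=0$, and we proceed by induction.

  (a) Since $r_{k-1}\le\rho_k$, the window of a position determines
  whether it is a candidate. The claim follows from the choice of
  $\gamma$.

  (b) Three anchors that are not in one chain span more than $\tau_k$.
  Three anchors in one chain span at least four steps of it, and hence
  at least $2\tau_{k-1}\ge\tau_k$.

  (c) Such a gap is not inside a chain. As the ends of chains are
  selected, every $(k-1)$-anchor strictly inside the gap is
  $k$-periodic. If there is none, we use induction. Otherwise the gap is
  covered by the windows of these anchors and by those of its
  $(k-1)$-gaps that are longer than $3\tau_{k-1}\ge2\tau_k$. All these
  fragments have periods at most $\tau_k$. Each overlaps the next in at
  least $2\tau_k$ symbols, so (P2) applies.
\end{proof}

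\begin{lemma}
  \label{lem:compute}
  Let $k\ge1$ and let $I$ be an interval of positions. Suppose that we
  have the sorted list of the $(k-1)$-anchors within distance $\rho_k$
  of $I$, and can compare their left $(k-1)$-contexts, and their right
  ones, in $O(1)$ time. Then the $k$-anchors in $I$ can be computed in
  $O(c+|I|/\tau_k)$ time.
\end{lemma}

\begin{proof}
  If the window of a $(k-1)$-anchor $i$ has a period $q\le\tau_k$, then
  $i-q$ is a $(k-1)$-anchor, by~(\ref{eq:slack}) and
  Lemma~\ref{lem:anchors}(a). By part~(b) this leaves $O(1)$ values of
  $q$. Each is checked by comparing the contexts of $i$ and $i-q$, which
  have length $\ell_{k-1}\ge\rho_k$. Two comparisons also give an
  initial label. After one round of coin tossing the labels have
  $O(\log\log n)$ bits. The decision for a candidate is then a function
  of $O(\gamma\log\log n)=o(\log n)$ bits. We slide these bits along the
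  chain in one word, and look up the decision in a table of size $o(n)$.
\end{proof}

\subsection{Leaving a periodic stretch}

For $k\ge1$, a \emph{$k$-run} is a fragment $T[\alpha,\beta)$ of length
at least $3\rho_k$ whose shortest period $p$ is at most $\tau_k$, and
which cannot be extended in either direction with period $p$. Its ends
may be infinite. There are no $k$-anchors deep inside a $k$-run, so we
need precise control of the first anchor near its end.

Every $k$-anchor $i$ has an \emph{exit value} $e_k(i)$, which is null
for $k=0$. For $k\ge1$, take the least $q$ with $1\le q\le\tau_k$ such
that $i-q$ is a $(k-1)$-anchor and $q$ is a period of $T[i-\rho_k,i)$.
Then $e_k(i)$ is the result of comparing the right $(k-1)$-contexts of
$i$ and $i-q$. If there is no such $q$, then $e_k(i)=e_{k-1}(i)$. Thus
$e_k(i)$ is obtained from level $k-1$ by $O(1)$ comparisons.

\begin{lemma}
  \label{lem:exit}
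  Let $T[\alpha,\beta)$ be a $k$-run with shortest period $p$. If
  $\beta$ is infinite, there is no $k$-anchor at or after
  $\alpha+\rho_k$. Otherwise there is a first such anchor $b$, called
  the \emph{exit} of the run, and
  \begin{enumerate}
  \item[(a)] $\beta-b$ depends only on the string $T[\beta-p,\beta)$;
  \item[(b)] $\beta-\rho_s<b\le\beta-\rho_s+p$, where $s\le k$ is the
    least positive integer with $\tau_s\ge p$;
  \item[(c)] $e_k(b)$ is the result of comparing $T[b,\infty)$ with
    $T[b-p,\infty)$. In particular, it determines $\beta-b$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  All positions in $[\alpha+\rho_s,\beta-\rho_s]$ are $s$-periodic,
  which proves the first claim. Let $\beta$ be finite, and let
  $J=[\alpha+r_{s-1},\beta-r_{s-1}]$. By Lemma~\ref{lem:anchors}(a),
  membership among the $(s-1)$-anchors is $p$-periodic on $J$. Moreover
  $J$ contains such an anchor. If it did not, we would have $s>1$, and
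  by Lemma~\ref{lem:anchors}(c) the fragment spanned by $J$ would have a
  period at most $\tau_{s-1}<p$. That fragment is longer than $\rho_s$,
  contradicting (P1). So any $p$ consecutive positions of $J$ include an
  $(s-1)$-anchor.

  Define $b$ as the first $(s-1)$-anchor after $\beta-\rho_s$.
  By~(\ref{eq:slack}), the $p$ positions after $\beta-\rho_s$ lie in
  $J$. Therefore $b$ satisfies (b). It also satisfies (a), because the
  anchors in $J$ are determined by symbols of the run. There is no
  candidate of level $s$ in $[\alpha+\rho_s,b)$, and hence none of any
  higher level.

  We show by induction that $b$ is a $j$-anchor for $j=s,\dots,k$. Its
  window at level $j$ starts inside the run, has at least $\rho_j$
  symbols in the run, and contains $T[\beta]$. If it had a period
  $q\le\tau_j$, then $p$ would divide $q$ by (P1). This would give
  $T[\beta]=T[\beta-q]=T[\beta-p]$, although the run ends at $\beta$.
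  So $b$ is a candidate. Since $b-(\alpha+\rho_s)>\rho_k$, it is the
  first of its chain, and it is selected. Thus $b$ is the first
  $k$-anchor at or after $\alpha+\rho_k$.

  Finally, $b-p\in J$ is an $(s-1)$-anchor, so by (P1) the value
  $e_s(b)$ is defined with $q=p$. The two contexts first differ at the
  symbol with offset $\beta-b<\rho_s\le\ell_{s-1}$, so (c) holds at
  level $s$. For $s<j\le k$ there is no $(j-1)$-anchor in
  $[b-\tau_j,b)$, and the value is inherited.
\end{proof}

This proof uses the selection rule only through Lemma~\ref{lem:anchors}
and the fact that the ends of a chain are selected. Its mirror image
therefore holds too. If $\alpha$ is finite, the last $k$-anchor $a$ at
or before $\beta-\rho_k$ is the \emph{left exit} of the run, and its
\emph{left exit value} determines $a-\alpha$.

\subsection{Describing a context by a triple}
\label{sub:triples}

Let $i$ be a $k$-anchor with $k\ge1$. Let $F$ be its right
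$(k-1)$-context, and let $M=\omega\ell_k$. Put $u=i+10\rho_{k-1}$, and
let $j$ be the first $(k-1)$-anchor at or after $u$, if there is one. We
define a triple $(F,\kappa,S)$ and an offset $\delta$.

\emph{Case A: $j\le u+3\rho_{k-1}$.} Let $\kappa=0$ and $\delta=j-i$,
and let $S$ be the right $(k-1)$-context of $j$.

\emph{Case B: there is no $(k-1)$-anchor in $[u,u+3\rho_{k-1}]$.} Then
$k\ge2$, and by Lemma~\ref{lem:anchors}(c) the fragment
$T[u,u+3\rho_{k-1})$ extends to a $(k-1)$-run $T[\alpha,\beta)$. If
$\beta$ is finite, the exit of this run is $j$. Indeed, the exit comes
after $u$ by Lemma~\ref{lem:exit}(b), and
$j\ge\alpha+\rho_{k-1}$. Let $\Pi$ be the string of length $\ell_k$ that
starts with $T[i,u+3\rho_{k-1})$ and continues with the period of the
run. Let $x$ be the $\lcp$ of $\Pi$ and the right $k$-context of $i$.
\begin{itemize}
\item If $x=M$, let $\kappa=0$, $\delta=\ell_k$ and $S=F$.
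\item Otherwise let $\kappa=-(M-x)$ if the context is smaller than
  $\Pi$, and $\kappa=M-x$ if it is larger. Let $\delta=j-i$, and let $S$
  be the right $(k-1)$-context of $j$. Here $j\le\beta<i+\ell_k$.
\end{itemize}

\begin{lemma}
  \label{lem:triples}
  These triples are a description of the right $k$-contexts of the
  $k$-anchors. The triple of $i$ can be computed in $O(c)$ time from the
  $(k-1)$-anchors in $[i,i+\ell_k)$, their entries and their exit
  values.
\end{lemma}

\begin{proof}
  Take two anchors, with triples $(F,\kappa,S)$ and $(F',\kappa',S')$.
  If $F\ne F'$, these prefixes give the order and the $\lcp$ of the
  contexts. Suppose $F=F'$. By Lemma~\ref{lem:anchors}(a), the string
  $F$ determines the $(k-1)$-anchors in $[u,u+3\rho_{k-1}]$, relative to
  $i$. So both anchors fall in the same case. They have the same
  $\delta$ in Case~A, and the same $\Pi$ in Case~B.

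  Suppose $\kappa\ne\kappa'$, so that we are in Case~B. Two strings that
  leave $\Pi$ at the same bit leave it in the same direction, hence
  $|\kappa|\ne|\kappa'|$. The context with the larger absolute value
  leaves $\Pi$ first, and its sign decides the order. This is the order
  of $\kappa$ and $\kappa'$, and the $\lcp$ is
  $M-\max(|\kappa|,|\kappa'|)$.

  Suppose $\kappa=\kappa'$. If this value is $0$ in Case~B, both
  contexts equal $\Pi$. If it is nonzero, the two runs end at the same
  offset and with the same last $p$ symbols. By
  Lemma~\ref{lem:exit}(a) they have the same $\delta$, and the contexts
  agree on their first $\delta$ symbols. The same is true in Case~A.
  Since $\delta+\ell_{k-1}\ge30\rho_{k-1}\ge\ell_k$, the strings $S$ and
  $S'$ cover the rest of the contexts. So $S\le S'$ implies the same
  inequality for the contexts, and their $\lcp$ is
  $\min(M,\omega\delta+\lcp(S,S'))$.

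  To compute the triple, scan the $O(c)$ given anchors for $j$. If it is
  not among them, we are in Case~B with $x=M$. Otherwise, in Case~B,
  Lemma~\ref{lem:exit}(c) gives $x$ and the sign of $\kappa$ from $j-i$
  and $e_{k-1}(j)$.
\end{proof}

Left contexts are described symmetrically.

\section{Implementation of the Index}
\label{sec:index}

We store the text in a doubly linked list, with $10\ell_K=O(n)$ copies
of \$ on each side. Position $i$ is represented by the cell of $T[i]$.
Reading beyond the stored part returns \$.

\subsection{Marks}
\label{sub:marks}

Anchors can be far apart, so we add further positions for navigation.
The \emph{$0$-marks} are all the stored positions. For $k\ge1$, the
\emph{$k$-marks} are a subset of the $(k-1)$-marks, consisting of all
the $k$-anchors and some \emph{fillers}. The two ends of the stored
string are always fillers. We maintain two invariants.
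\begin{enumerate}
\item Consecutive $k$-marks are at most $8\tau_k$ apart.
\item Any two fillers of level $k$ are at least $\tau_k$ apart.
\end{enumerate}
The fillers may depend on the history of the text. If consecutive
$k$-marks $a<b$ violate the first invariant, we add as a filler the
first $(k-1)$-mark at or after $a+\tau_k$, and repeat as needed. The new
filler is at most $a+\tau_k+8\tau_{k-1}\le a+7\tau_k<b-\tau_k$, so the
second invariant is preserved.

The $k$-marks form a doubly linked list that stores the distances
between neighbors. The copies of a mark on adjacent levels are linked.
By the second invariant and Lemma~\ref{lem:anchors}(b), an interval of
length $d$ contains $O(1+d/\tau_k)$ marks of level $k$. The marks thus
form a skip list with $O(1)$ steps per level and $O(c)$ marks at the
top. In $O(\log n)$ time we can convert between the index and the cell
of a position, and find the nearest mark to its left on every level,
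with its index. We can also jump from a cell by a distance $d$ in
$O(\log(d+2))$ time, by climbing only until $\tau_k\ge d$ or $k=K$.

\subsection{Records}

Level $k$ has two lexicons, holding the right and the left $k$-contexts
of the stored $k$-anchors. Those of level $0$ are maintained directly.
The others use Lemmas~\ref{lem:lexicon} and~\ref{lem:triples}.

Let $k_0$ be the least level with $\ell_{k_0}\ge L$. On every level
$k\ge k_0$, the anchors are also the points of an instance of
Theorem~\ref{the:range}. Its lists $X$ and $Y$ are the items of the two
lexicons in their stored order. Its capacity is $N=O(n/\tau_k)$ and its
fan-out is $B_k=\lceil2\ell_k/L\rceil\ge2(4/3)^{k-k_0}$. The heights
$h_k=O(\log n/\log B_k)$ therefore satisfy
\begin{equation}
  \label{eq:harmonic}
  \sum_{k=k_0}^{K}h_k
  =O\Bigl(\sum_{k=k_0}^{K}\frac{\log n}{k-k_0+1}\Bigr)
  =O(\log n\log\log n).
\end{equation}

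The \emph{record} of a $k$-anchor $i$ consists of its two items and, for
$k\ge1$, the following data:
\begin{itemize}
\item the triples of the two items, and the two exit values of $i$;
\item if the preceding $k$-anchor $a$ satisfies $i-a\le2\ell_k$, the
  number $i-a$ and a copy of the left exit value of $a$;
\item if $k\ge k_0$, the point of $i$ in the range structure.
\end{itemize}
The strings and numbers in the record are determined by
$T[i-3\ell_k,i+3\ell_k)$. Its triples use only entries of
$(k-1)$-anchors within distance $\ell_k$ of $i$.

Marks and lexicons take $\sum_kO(n/\tau_k)=O(n)$ words. The range
structures take $\sum_{k\ge k_0}O(n\log n/\tau_k)$ words. This is also
$O(n)$, because $\tau_{k_0}\ge L/(20c)=\Omega(\log n)$.

\subsection{Implementing the edits}

\begin{lemma}
  \label{lem:update}
  After an edit, all marks and records can be restored deterministically
  in $O(\lambda^2\log n)$ worst-case time.
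\end{lemma}

\begin{proof}
  An edit divides the stored string into \emph{pieces} at no more than
  three \emph{cuts}. It may add or drop a piece of one symbol, and it
  joins the pieces at no more than three \emph{seams}. The \emph{zone}
  of level $k$ consists of the positions within distance $4\ell_k$ of a
  cut (before the edit) or of a seam (after it). The $k$-marks outside
  the zone \emph{survive}.

  Outside the zone, the set of $k$-anchors and the contents of their
  records do not change. A surviving record uses entries of
  $(k-1)$-anchors at distance more than $3\ell_k\ge4\ell_{k-1}$ from
  every cut. These anchors survive too, so the entries stay in place. A
  surviving $k$-mark is also a surviving $(k-1)$-mark, and the surviving
  fillers still satisfy the second invariant. Hence it suffices to
  rebuild the zones, as follows.
  \begin{enumerate}
  \item On every level, list the $O(c)$ marks in the zone. Note the
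    first and last surviving mark of each piece, with their indices.
  \item For $k=K,\dots,0$, remove the records in the zone and, if
    $k\ge1$, the marks. In this order no entry is deleted while a triple
    uses it.
  \item Relink the cells of the text, and insert the items of level $0$
    in the new zone.
  \item For $k=1,\dots,K$, compute the $k$-anchors of the new zone by
    Lemma~\ref{lem:compute}. Link them with the surviving sublists,
    whose new indices follow from the lengths of the pieces. The new
    links span a total distance $O(\ell_k)$; add fillers along them.
    Compute the exit values of the new anchors. Then, one anchor at a
    time, complete the record and insert its items and its point.
  \end{enumerate}
  When step~4 treats level $k$, level $k-1$ is already correct. Its
  lexicons supply the constant-time comparisons that are needed.

  Level $0$ inserts $O(c)$ items in $O(c\log n)$ time each. Every other
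  level handles $O(c)$ records in $O(c+\lambda)$ time each, plus
  $O(h_k\lambda)$ each if $k\ge k_0$. By~(\ref{eq:harmonic}) the total
  is $O(c\lambda\log n\log\log n)$, which is $O(\lambda^2\log n)$.
\end{proof}

\section{Searching for Long Patterns}
\label{sec:long}

Let $P=P[0,m)$ with $L<m\le n$, and let $k$ be the least level with
$\ell_k\ge m$. Then $k\ge k_0\ge1$, and
$\ell_k\ge m>\ell_{k-1}>13\rho_k$.

\subsection{Searching around an anchor}

For $0\le d\le m$, let $\Search(d)$ be the set of $k$-anchors $i$ such
that $P$ occurs at $i-d$.

\begin{lemma}
  \label{lem:search}
  The set $\Search(d)$ can be listed in $O(m+\occ)$ time.
\end{lemma}

\begin{proof}
  We want the anchors whose left context starts with the reverse of
  $P[0,d)$ and whose right context starts with $P[d,m)$. This is one
  query of Theorem~\ref{the:range}, with at most $\occ$ answers. We
  perform its tests as in Section~\ref{sub:fly}, and each jump takes
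  $O(\log m)$ time by Section~\ref{sub:marks}. The total is
  \[
    O\bigl(m+B_kh_k(\lambda+\log m)+\occ\bigr).
  \]
  Since $m\le B_kL$, we have $\log m=O(\lambda+\log B_k)$. Together with
  $h_k\log B_k=O(\log n)$, this gives $h_k(\lambda+\log m)=O(L)$.
  Finally, $B_kL=O(\ell_k)=O(m)$.
\end{proof}

\subsection{Choosing the offset}

We pad $P$ with \$ and compute its anchors on levels $1,\dots,k$, as if
it were the text. To compare contexts we use suffix arrays with range
minimum queries~\cite{KSB,BF}, built for $P$ with $O(m)$ padding and for
its reverse. They give the first mismatching symbols in $O(1)$ time,
and the first differing bit is then found by table lookup. Only equality
of symbols matters for these arrays, so we first rename the symbols to
$O(m)$ consecutive integers. This takes $O(m)$ time: we split the
positions into groups by each of the $O(1)$ base-$n$ digits in turn,
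using a permanent scratch array of size $n$. By Lemma~\ref{lem:compute},
all the anchors are found in $\sum_{j\le k}O(m/\tau_j)=O(m)$ time.

There are three cases.

\emph{Case 1: $P$ has a $k$-anchor $d\in[2\rho_k,m-2\rho_k]$.} By
Lemma~\ref{lem:anchors}(a), if $P$ occurs at $x$ then $x+d$ is a
$k$-anchor of $T$. So $\Search(d)$ gives all the occurrences.

Otherwise, by Lemma~\ref{lem:anchors}(c), the fragment
$P[2\rho_k,m-2\rho_k)$ extends to a $k$-run contained in $P$. We compute
its shortest period $p$ and its ends in $O(m)$ time.

\emph{Case 2: the run is not all of $P$.} By symmetry, suppose that it
ends at $\beta<m$, and let $d$ be its exit. If $P$ occurs at $x$, then
$T$ has a $k$-run with shortest period $p$ that ends at $x+\beta$, with
the same last $p$ symbols. Its exit is $x+d$ by
Lemma~\ref{lem:exit}(a). Again $\Search(d)$ gives all the occurrences.

\emph{Case 3: $P$ has shortest period $p\le\tau_k$.} This case is
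treated next.

\subsection{Periodic patterns}

Every occurrence of $P$ lies in a unique $k$-run $T[\alpha,\beta)$ with
shortest period $p$, and this run is finite. Since $P[0,p)$ is
primitive, the occurrences in the run are the positions of
$[\alpha,\beta-m]$ in one residue class modulo $p$. It is therefore
enough to find the last occurrence and the left end of each such run.

Let $x$ be the last occurrence, so that $m\le\beta-x<m+p$. Let $b$ be
the exit of the run, and let $s$ be as in Lemma~\ref{lem:exit}(b). Then
$d=b-x$ satisfies
\begin{equation}
  \label{eq:offset}
  m-\rho_s<d<m-\rho_s+2p .
\end{equation}
By~(\ref{eq:slack}) we have $r_{s-1}\le d\le m-r_{s-1}$. As $b$ is an
$(s-1)$-anchor of $T$, it follows that $d$ is an $(s-1)$-anchor of $P$.
By Lemma~\ref{lem:anchors}(b), only $O(1)$ such anchors of $P$
satisfy~(\ref{eq:offset}). We compute $\Search(d)$ for all of them, in
$O(m+\occ)$ time, and filter the answers.

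Let $i\in\Search(d)$. Let $T[\alpha,\beta)$ be the run containing the
occurrence at $i-d$, and let $b$ be its exit. We have
$\alpha+12\rho_k<i\le\beta$, and so $b\le i<b+\rho_k$. If $i>b$, the
$k$-anchor preceding $i$ is at distance less than $\rho_k$. If $i=b$,
it lies before $\alpha+\rho_k$, at distance more than $\rho_k$. The
record of $i$ thus tells whether $i=b$. In that case $e_k(i)$ gives
$\beta-i$, and we can check whether the occurrence is the last one. We
keep only the pairs $(i,d)$ that pass both checks, which leaves exactly
one pair per run.

The $k$-anchor $a$ preceding $b$ is the left exit of the run, because
$a<\alpha+\rho_k\le\beta-\rho_k<b$. Hence $b-a$ and the left exit value
of $a$ give $b-\alpha$. If $b-a\le2\ell_k$, both are in the record of
$b$. Otherwise we walk from $b$ to $a$ along the $k$-marks, in
$O((b-a)/\tau_k)$ steps. In this case $b-a>2m$, so the run contains
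$\Omega((b-a)/p)$ occurrences, which pay for the walk. We then report
all the occurrences in the run as offsets from $b$. This proves the
following.

\begin{lemma}
  \label{lem:long}
  The occurrences of a pattern of length $m>L$ can be reported
  deterministically in $O(m+\occ)$ time.
\end{lemma}

\section{Searching for Short Patterns}
\label{sec:short}

For $m\le L$ we keep two more lexicons, each with one item per stored
position $i$. The lexicon $\GGG$ holds the strings $T[i,i+\lambda)$ and
is maintained directly. The lexicon $\HHH$ holds the strings
$T[i,i+L)$. The item of $i$ in $\HHH$ has the triple $(F,0,S)$, where
$F$ is the entry of $i$ in $\GGG$ and $S$ is the entry of $i+\lambda$ in
$\HHH$ itself. (Beyond the stored string we use the entry $\$^L$.) The
string of the item is the prefix of length $L$ of $FS$, so these triples
are a description. The proof of Lemma~\ref{lem:lexicon} applies
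unchanged, provided that the entry $S$ exists when the item is inserted.

We also keep a compacted trie of the entries of $\GGG$. A node stores
its string depth and the first and last entries below it. Edge labels
are read from the text, through an item of the first entry. Children are
found by \emph{lookups} in a dictionary indexed by a node and a symbol.
All these structures take $O(n)$ words.

\subsection{Queries}

Given a string $Q$ with $|Q|\le\lambda$, we descend the trie by the
branching symbols only, and then check $Q$ against one item. This gives
the interval of entries of $\GGG$ that start with $Q$, using $O(|Q|)$
steps and lookups.

Write $P=P_1\cdots P_tQ$, where $|P_j|=\lambda$ and
$1\le|Q|\le\lambda$. Find the interval of $Q$ in $\GGG$. The items of
$\HHH$ that start with $Q$ are those whose first component is in this
interval. Two searches among the triples find the first and last of
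them, and so the interval of $Q$ in $\HHH$.

Now suppose that $[S_1,S_2]$ is the interval of $P_{j+1}\cdots P_tQ$ in
$\HHH$, and find the entry $F$ of $P_j$ in $\GGG$. The items that start
with $P_j\cdots P_tQ$ are those whose triples lie between $(F,0,S_1)$
and $(F,0,S_2)$. Two more searches give their interval. If any of these
sets is empty, $P$ does not occur. Otherwise we list the items of the
final interval.

The searches take $O((t+1)\lambda)$ time, which is $O(m)$ if $t\ge1$.
If $t=0$ we omit them, and list the items of the interval in $\GGG$. In
both cases a query takes $O(m+\occ)$ time and $O(m)$ lookups.

\subsection{Edits}

Call an item \emph{obsolete} if its fragment crosses a cut. We insert
the new items before removing the obsolete ones, so that every item of
$\HHH$ has a valid triple at all times.
\begin{enumerate}
\item Before the text changes, give each of the $O(\lambda)$ obsolete
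  items of $\GGG$ a private copy of its string.
\item After it changes, insert into $\GGG$ and its trie the fragments of
  length $\lambda$ that cross a seam.
\item Insert into $\HHH$ the $O(L)$ fragments of length $L$ that cross a
  seam, from right to left. When $i$ is inserted, the current item of
  $i+\lambda$ is already present.
\item Recompute the triples of the $O(\lambda)$ remaining positions $i$
  for which $T[i,i+\lambda+L)$ crosses a seam.
\item Remove the triples of the obsolete items. Then remove these items,
  updating the trie.
\end{enumerate}
The insertions into $\GGG$ take $O(\lambda\cdot\lambda\log n)$ time, and
the work on $\HHH$ takes $O(L\lambda)$ time. Both are
$O(\lambda^2\log n)$. A change to the trie concerns one path of
$O(\lambda)$ nodes. So the trie needs $O(\lambda^3)$ time and
$O(\lambda^2)$ dictionary operations per edit.

\subsection{Combining the parts (Theorem~\ref{the:main})}

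For a constant alphabet the dictionary is an array in each node. For a
larger alphabet we use the hash table of~\cite{DM}, which has linear
space, constant worst-case lookup time, and constant update time with
high probability. Together with Lemmas~\ref{lem:update}
and~\ref{lem:long}, this gives $O(n)$ space, $O(\lambda^2\log n)$ time
per edit and $O(m+\occ)$ time per query.

We may instead use the deterministic structure of~\cite{AT} as the
dictionary. The update bound is unchanged. Only patterns with $m\le L$
are slowed down, by an additive $O(m\lambda)=O(\lambda^2\log n)$. This
proves Theorem~\ref{the:main}, given Theorem~\ref{the:range}.

\section{Implementation of the Range Structure}
\label{sec:range}

We now prove Theorem~\ref{the:range}. The structure is a range tree of
fan-out $B$ whose secondary lists are represented by colors, in the
spirit of~\cite{Mor}. Its layers are not required to be nested, which
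makes worst-case updates simple. At first we let a deleted point stay in
$X$ and $Y$ as a \emph{dead} point, and assume that at most $3N$ points
are ever inserted. Both lists support order queries, and the live points
carry a reserved color.

\subsection{Blocks}

For each $j=0,\dots,h$ we partition $X$ into intervals called
\emph{$j$-blocks}. A $j$-block has at most $B^j$ points, and is
\emph{full} if it has exactly $B^j$. Of any two adjacent $j$-blocks, at
least one is full. Hence an interval of at most $B^{j+1}$ points meets
$O(B)$ of them. Each point knows its blocks, and each block knows its
ends and its size.

A new point joins the block of a neighbor. If this block overflows, its
last point moves to the next block, provided that one exists and is not
full. Otherwise that point forms a new block. The invariant is
preserved, and at most one old point changes its $j$-block. Since
$B^h\ge3N$, there is only one $h$-block.

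Every block has its own color. A live point has $h+1$ tokens at its
place in $Y$, with the colors of its blocks. The tokens of one color are
also doubly linked in order, which costs one colored search per
insertion. An update changes $O(h)$ tokens and takes $O(h\lambda)$ time.
The space is $O(Nh)$.

\subsection{Queries}

We extend a test to dead points by applying it to the nearest preceding
live point, answering ``before'' if there is none. The extended test is
still monotone, and costs $O(\lambda)$ extra time. To find the first
point that is not before the query interval, we descend from $j=h$. The
$(j+1)$-block that contains this point meets $O(B)$ of the $j$-blocks.
Testing their last points identifies the $j$-block that contains it. The
other end is found likewise. We keep blocks on $Y$ as well, only for
this purpose. All four ends are thus found with $O(Bh)$ tests, in
$O(Bh\lambda)$ time.

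Let $I$ be the resulting interval of $X$. Let $I_j$ be the union of the
$j$-blocks contained in $I$, so that $I_0=I$, and put
$I_{h+1}=\emptyset$. For every $j$, collect the $j$-blocks contained in
$I$ but not in $I_{j+1}$. These blocks cover $I$, since a point is
covered at the largest $j$ for which it belongs to $I_j$. For $j<h$, the
set $I\setminus I_{j+1}$ lies within two $(j+1)$-blocks. So we collect
$O(B)$ blocks for each $j$, and find them by walking inwards from the
ends of $I$.

The collected blocks form $O(h)$ sorted sequences, which we merge in
$O(Bh\log(h+1))=O(Bh\lambda)$ time. A greedy scan extracts a minimal
cover of $I$. In a minimal cover by intervals, no point is covered more
than twice. For each block of the cover, one colored search finds its
first token in the interval of $Y$. We follow the links from there to
the end of that interval, in $O(1)$ time per token. Each answer is met
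at most twice, and a temporary flag removes the repetitions.

\subsection{Removing dead points}

We use global rebuilding~\cite{Ove}, in phases of $N$ updates. During a
phase one copy of the structure answers the queries, while a second is
built from scratch. Each update is applied to both copies, except that a
deletion of a point not yet copied concerns only the first. Each update
also copies one more live point, if any remains. The places of a point
in the second copy are found by giving a reserved color, in the first
copy, to the live points already copied.

At the end of the phase the second copy is complete and takes over. The
old copy is dismantled during the next phase, three points per update. A
copy receives at most $2N$ points while it is built, and at most $N$
while it is in use. The bounds change only by constant factors, and
Theorem~\ref{the:range} follows.

\section{A Lower Bound}
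\label{sec:lower}

Fredman and Saks~\cite{FS} consider an array of $N$ bits, initially
zero, under flips of a bit and queries for the parity of a prefix. They
show that in the cell-probe model with cells of $O(\log N)$ bits, some
sequence of $N$ operations needs $\Omega(N\log N/\log\log N)$ probes.
The next theorem is a simple consequence.

\begin{theorem}
  \label{the:lower}
  Consider an index for texts of length at most $n$ over three symbols,
  with cells of $O(\log n)$ bits. If it decides in
  $o(\log n/\log\log n)$ time whether a pattern of length two occurs,
  then Insert or Delete takes $\Omega(\log n/\log\log n)$ time in the
  worst case, regardless of space.
\end{theorem}

\begin{proof}
  Let $N=\lfloor\sqrt n/4\rfloor$. Start from the index of the text
  $0101\cdots$ of length $4N(N+1)$, with positions counted from $0$.
  This memory state is fixed, so it is free in the cell-probe model. To
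  flip bit $j\in\{1,\dots,N\}$, insert a $0$ at position $4Nj$.

  After at most $N$ flips, consider the symbol at position $x=4Nj+2N$.
  It has always been in $[x-N,x]$, where no insertion takes place, so it
  is an original symbol. It was shifted exactly once for each flip of a
  bit in $\{1,\dots,j\}$. Since $x$ is even, the symbol equals the
  parity of the first $j$ bits. To read it, insert $\#$ at position $x$,
  ask whether $\#1$ occurs, and delete $\#$. Each operation on the array
  thus takes at most two edits and one query.
\end{proof}

\end{document}
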